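\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Bilinear multipliers and curvature]{Bilinear Fourier multipliers with a jump across a curved hypersurface}
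\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bilinear Fourier multiplier operators on $\R^2$ whose symbols jump across a hypersurface in $\R^4$. Strict convexity of the hypersurface is known to rule out boundedness outside the local $L^2$ range. We show that inside this range curvature is not an obstruction: the operator is bounded whenever the hypersurface consists of the triangles with vertices on three transversal curves. In particular, there is a bounded convex domain with a positively curved piece of boundary whose characteristic function is a bilinear multiplier throughout the open local $L^2$ range. We also obtain a weak type estimate on $L^2\times L^2$, and we prove that the structural assumption cannot be omitted, since an arbitrarily small smooth perturbation of the hypersurface may destroy all bounds in the Banach range.
\end{abstract}

\maketitle

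\section{Introduction and overview of the results}\label{S:intro}

The $L^2$ theory of linear Fourier multipliers is contained in the Plancherel identity: the operator $f\mapsto(\sigma\wh f\,)^\vee$ is bounded on $L^2(\R^n)$ exactly when $\sigma$ is bounded. For other exponents the geometry of the singularities of $\sigma$ matters. By Fefferman's theorem~\cite{F}, a jump across a curved hypersurface is incompatible with $L^p$-boundedness for every $p\neq2$.

The bilinear multiplier operator with a bounded symbol $m$ on $\R^{2n}$ is given, on Schwartz functions, by
$$
T_m(f,g)(x)=(2\pi)^{-2n}\int_{\R^n}\int_{\R^n}m(\xi,\eta)\wh f(\xi)\wh g(\eta)e^{ix\cdot(\xi+\eta)}\,d\xi\,d\eta .
$$
We consider its boundedness from $L^{p_1}\times L^{p_2}$ to $L^p$, always assuming that $1/p=1/p_1+1/p_2$, and we write $p_3=p'$. The role of the exponent $2$ is now played by the \emph{local $L^2$ range}
\begin{equation}\label{E:local}
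2<p_1,p_2,p_3<\infty,
\end{equation}
a triangle of exponents which has the estimate $L^2\times L^2\to L^1$ as a vertex.

There is no Plancherel theorem in this setting. B\'enyi and Torres~\cite{BT} showed that the estimate at that vertex can fail even if all derivatives of $m$ are bounded. What has to be added to boundedness was investigated in~\cite{GHS,KMT}, and Slav\'ikov\'a~\cite{S} found the sharp condition on the distribution function of the derivatives, namely $(I-\Delta)^{s/2}m\in L^{4,\infty}(\R^{2n})$ with $s>n/2$. A condition of this kind makes $m$ continuous. It therefore leaves out the symbols which, in the linear theory, distinguish $L^2$ from all other spaces: the characteristic functions of curved domains. These symbols are the subject of the present paper.

\medskip
Let us recall what is known about them. If $n=1$, half-planes correspond to the bilinear Hilbert transforms of Lacey and Thiele~\cite{LT}, and curvature of the boundary does no harm. Grafakos and Li~\cite{GL} proved that the disc is a bilinear multiplier in the range~\eqref{E:local}. Other curves were treated by Muscalu~\cite{M}, and Lipschitz curves avoiding the degenerate directions by Chen, Hsu and Lin~\cite{CHL}.

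If $n\geq2$, Fefferman's argument comes into play. Diestel and Grafakos~\cite{DG} showed that the ball is not a bilinear multiplier when one of $p_1,p_2,p_3$ is less than $2$. Grafakos and Reguera~\cite{GR} extended this to smooth strictly convex bodies, and Gautam~\cite{G} proved that, for $n=2$, strict convexity near a single boundary point is enough. None of these theorems applies in the range~\eqref{E:local}. Positive results in that range have been scarce, because a generic half-space in $\R^4$ already gives the triangular Hilbert transform
\begin{equation}\label{E:tht}
\operatorname{p.v.}\int_\R f(x_1+t,x_2)\,g(x_1,x_2+t)\,\frac{dt}{t},
\end{equation}
the case left open by Demeter and Thiele~\cite{DT}. Its $L^3\times L^3\to L^{3/2}$ boundedness was established only recently in~\cite{OA}. Curved examples are obtained from cylinders over planar domains~\cite{G}, but to our knowledge it was not known whether a jump across a strictly convex hypersurface in $\R^4$ can be a bilinear multiplier for any exponents at all.

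\medskip
The goal of this paper is to show that it can. We call a smooth hypersurface $\Sigma\subset\R^2\times\R^2$ \emph{triangular} if near each of its points it is parametrized by
\begin{equation}\label{E:triangular}
\xi=c_1(\alpha_1)-c_2(\alpha_2),\qquad \eta=c_2(\alpha_2)-c_3(\alpha_3),
\end{equation}
where $c_1,c_2,c_3$ are smooth plane curves with pairwise linearly independent tangent vectors. Thus $\xi$ and $\eta$ are two sides of a triangle with one vertex on each curve. Three lines give the hyperplane associated with~\eqref{E:tht}. Three arcs of the unit circle give the hypersurface
$$
|\xi|\,|\eta|\,|\xi+\eta|=2\,|\det(\xi,\eta)|
$$
of triangles with circumradius one, which is strictly convex at every acute triangle. Section~\ref{S:comparison} contains further examples and an intrinsic form of the definition.

Our main result is the following theorem.

\begin{thm}\label{T:main}
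Let $\Phi$ be a smooth real function with non-vanishing gradient on an open set $U\subset\R^4$, and assume that its zero set is a triangular hypersurface. Let $\chi\in C_c^\infty(U)$ and $m=\chi\one_{\{\Phi>0\}}$. Then $T_m$ extends to a bounded operator from $L^{p_1}(\R^2)\times L^{p_2}(\R^2)$ to $L^p(\R^2)$ for all exponents satisfying~\eqref{E:local}, and from $L^2(\R^2)\times L^2(\R^2)$ to $L^{1,\infty}(\R^2)$.
\end{thm}

The space $L^{1,\infty}$ cannot be replaced by $L^1$; see Remark~\ref{R:strong}. The range~\eqref{E:local} cannot be enlarged beyond its closure either. This is part of the next theorem, which shows that Fefferman's obstruction disappears inside the local $L^2$ range and that Gautam's theorem is sharp.

\begin{thm}\label{T:convex}
There is a bounded convex domain $\Omega\subset\R^4$, whose boundary is smooth and has positive principal curvatures near some point, with the following property. If $1<p_1,p_2,p<\infty$, then $T_{\one_\Omega}$ is bounded from $L^{p_1}(\R^2)\times L^{p_2}(\R^2)$ to $L^p(\R^2)$ when $\min\{p_1,p_2,p_3\}>2$, and unbounded when $\min\{p_1,p_2,p_3\}<2$.
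\end{thm}

In view of the results for $n=1$, one might expect Theorem~\ref{T:main} to hold for every smooth hypersurface whose tangent hyperplanes are triangular. This is false.

\begin{thm}\label{T:perturbation}
Let $\Phi$ be as in Theorem~\ref{T:main} and let $\Phi(z_0)=0$. There is a real function $\psi\in C_c^\infty(U)$, vanishing to infinite order at $z_0$ and arbitrarily small in the $C^\infty$ topology, with the following property. If $\chi\in C_c^\infty(U)$, $\chi(z_0)\neq0$ and $m=\chi\one_{\{\Phi+\psi>0\}}$, then $T_m$ is unbounded from $L^{p_1}(\R^2)\times L^{p_2}(\R^2)$ to $L^p(\R^2)$ for all $1\leq p_1,p_2,p\leq\infty$.
\end{thm}

Consequently, both behaviors occur among strictly convex hypersurfaces, and they cannot be told apart by the Taylor expansion at a point. We do not obtain a characterization of all admissible hypersurfaces, and our theorems say nothing about the ball.

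\medskip
Let us comment on the proof of Theorem~\ref{T:main}. The overall scheme comes from the flat case. Energy arguments for entangled forms go back to Kova\v c~\cite{K} and, in a Gaussian version, to Durcik~\cite{D}. We attribute to~\cite{OA} the ideas of regarding the three functions as matrices, attaching a trace functional to each vertex of the triangle, using Gaussians of unequal widths, and bounding the cyclic trace by the dissipation of these functionals. No novelty is claimed for them, nor for the trace inequality in Lemma~\ref{L:trace}. The theorems of~\cite{OA} are not used.

Curvature creates two errors which have the same size at every scale and so cannot be summed. The first consists of mixed second derivatives of the energy. We remove it exactly by replacing the Laplacian in the heat equation with a wave operator. Its symbol is positive on the tangents of one curve and negative on the tangents of the other two, and we run the two groups in opposite directions. The indefinite symbol then produces a second error, of the wrong sign. We absorb it by enlarging the matrices so that multiplication by the slope of a curve becomes a small multiple of a shift.

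\medskip
{\it Notation.} We write $\wh f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$. For functions on $\R^2$ we put
$$
\Lambda_m(f_1,f_2,f_3)=\iint m(\xi_1,\xi_2)\wh{f_1}(\xi_1)\wh{f_2}(\xi_2)\wh{f_3}(\xi_3)\,d\xi_1d\xi_2,\qquad \xi_3=-\xi_1-\xi_2,
$$
which is a constant multiple of $\int T_m(f_1,f_2)f_3$. Indices in $\{1,2,3\}$ are understood modulo $3$, and $e^\perp$ is the rotation of $e\in\R^2$ by a right angle. The operator, Hilbert--Schmidt and trace norms are denoted by $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_{\tr}$. We set $\cM f=(M|f|^2)^{1/2}$, where $M$ is the Hardy--Littlewood maximal operator. The constant $C$ and the constants implicit in $\lesssim$ may depend on the curves, the cutoff functions and the exponents.

\section{Two elementary lemmas}\label{S:lemmas}

Let $\Gamma\geq0$ be a bounded operator on a Hilbert space and let $\lambda>0$. On Hilbert--Schmidt operators we use the norm
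\begin{equation}\label{E:bracket}
[X]_{\Gamma,\lambda}=\|(\lambda+\Gamma)^{-1/2}X(\lambda+\Gamma)^{-1/2}\|_\HS\leq\lambda^{-1}\|X\|_\HS,
\end{equation}
omitting $\lambda$ when it is fixed. If $\Gamma$ and $X=X^*$ are of trace class, then the function $g(t)=\log\det(I+\lambda^{-1}(\Gamma+tX))$ satisfies
\begin{equation}\label{E:logdet}
0\leq g(0)\leq\lambda^{-1}\tr\Gamma,\quad g'(0)=\tr\big((\lambda+\Gamma)^{-1}X\big),\quad g''(0)=-[X]_{\Gamma}^2 .
\end{equation}
See~\cite{Si} for the basic properties of Fredholm determinants.

\begin{lm}\label{L:transfer}
Let $\Gamma,\Gamma'\geq0$, and let $Z_1,Z_2$ be bounded operators such that $Z_i^*(\lambda+\Gamma)Z_i\leq C_i(\lambda+\Gamma')$. Then
$$
[Z_1^*XZ_2]_{\Gamma'}\leq(C_1C_2)^{1/2}[X]_\Gamma .
$$
In particular, $[X]_{\Gamma'}\leq[X]_\Gamma$ if $\Gamma\leq\Gamma'$.
\end{lm}

\begin{proof}
The operators $Y_i=(\lambda+\Gamma)^{1/2}Z_i(\lambda+\Gamma')^{-1/2}$ have norm at most $C_i^{1/2}$, and the left-hand side equals $\|Y_1^*(\lambda+\Gamma)^{-1/2}X(\lambda+\Gamma)^{-1/2}Y_2\|_\HS$.
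\end{proof}

\begin{lm}\label{L:trace}
Let $A$ be a self-adjoint Hilbert--Schmidt operator, let $d_1,d_2,d_3$ be operators of norm at most $1$, and let $\tau_0>0$. Then
$$
|\tr(d_1Ad_2Ad_3A)|\leq\tau_0\|A\|_\HS^2+8\sum_{\substack{\tau\in2^\Z\\ \tau_0\leq\tau\leq2\|A\|}}\tau^3\sum_{j=1}^3[Ad_jA]^2_{A^2,\tau^2}.
$$
\end{lm}

\begin{proof}
Set $A_{\leq\tau}=A\one_{[0,\tau]}(|A|)$ and $A_\tau=A_{\leq\tau}-A_{\leq\tau/2}$. Let $\tau_*$ be the largest dyadic number less than $\tau_0$. If all three factors $A$ are replaced by $A_{\leq\tau_*}$, the trace is at most $\tau_0\|A\|_\HS^2$ in absolute value. By telescoping, the rest is a sum, over the indicated $\tau$, of three traces. In each of them one factor is $A_\tau$, and the other two, $A'$ and $A''$, belong to $\{A_{\leq\tau},A_{\leq\tau/2}\}$.

Consider the trace in which $A_\tau$ stands between $d_1$ and $d_2$. We write $A_\tau=A_\tau GA_\tau$ with $\|G\|\leq2/\tau$ and obtain
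$$
|\tr(d_1A_\tau d_2A'd_3A'')|\leq\frac2\tau\|A''d_1A_\tau\|_\HS\|A_\tau d_2A'\|_\HS .
$$
Since $\tau^2+A^2\leq2\tau^2$ on the range of $\one_{[0,\tau]}(|A|)$, the last two norms are at most $2\tau^2[Ad_1A]_{A^2,\tau^2}$ and $2\tau^2[Ad_2A]_{A^2,\tau^2}$. The other two traces are treated cyclically, and we finish by using $ab+bc+ca\leq a^2+b^2+c^2$.
\end{proof}

\section{A matrix representation of the multiplier}\label{S:matrix}

In this section and the next one we work near a fixed point $z_0$ of a triangular hypersurface $\Sigma$. The validity of our estimates is not affected if $m(\xi,\eta)$ is replaced by $m(G\xi+\xi_0,G\eta+\eta_0)$ with an invertible matrix $G$. Fix unit vectors $e_1,e_2,e_3$ with zero sum. Suitable nonzero multiples of the three tangent vectors at $z_0$ have zero sum as well, and a linear map takes them to $e_1,e_2,e_3$. We may thus assume that $z_0=0$ and
$$
c_j(\alpha)=\alpha e_j+\phi_j(\alpha)e_j^\perp,\qquad\phi_j(0)=\phi_j'(0)=0 .
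$$
After cutting off $\phi_j$ outside a small interval, we may also assume that $\phi_j\in C_c^\infty(\R)$ and that the slopes $\theta_j=\phi_j'$ satisfy
$$
|\theta_j|\leq\eps/2,\qquad\text{where }\eps=1/100 .
$$
For $j\neq k$, the map $\kappa_{jk}(\alpha,\beta)=c_j(\alpha)-c_k(\beta)$ is then a diffeomorphism of $\R^2$, and all derivatives of positive order of $\kappa_{jk}$ and $\kappa_{jk}^{-1}$ are bounded. We denote by $h^\flat(\alpha,\beta)=\int_0^1h'(\beta+t(\alpha-\beta))\,dt$ the divided difference of a function $h$.

Let $\cH=L^2(\R;\ell^2)$, where $\ell^2$ is indexed by the non-negative integers. Operators on $L^2(\R)$ act on $\cH$ coordinatewise. They commute with the forward shift $S$ of $\ell^2$, which is an isometry. Consider the column vectors
$$
v_j(\alpha)=\big((\theta_j(\alpha)/\eps)^l\big)_{l\geq0}\in\ell^2 .
$$
Given $f_1,f_2,f_3\in L^2(\R^2)$, let $F_{j,j+1}$ be the Hilbert--Schmidt operator on $\cH$ with kernel
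$$
\wh{f_j}\big(c_j(\alpha)-c_{j+1}(\beta)\big)\,v_{j+1}(\beta)v_j(\alpha)^\top,
$$
and let $F_{j+1,j}=F_{j,j+1}^*$. The kernel of each $F_{jk}$ is a scalar multiple of $v_k(\beta)v_j(\alpha)^\top$, and $\theta_jv_j^\top=\eps v_j^\top S$. Hence
\begin{equation}\label{E:shift}
\theta_jF_{jk}=\eps F_{jk}S,\qquad j\neq k .
\end{equation}
This identity is the only reason for introducing the vectors $v_j$.

Next, we define the indefinite quadratic forms
$$
L_j(\xi)=(\xi\cdot e_j)^2-7(\xi\cdot e_j^\perp)^2 .
$$
We have $L_j(e_j)=1$ and $L_j(e_k)=-5$ for $k\neq j$, and so
\begin{equation}\label{E:widths}
\tfrac12\leq L_j(c_j')\leq1,\qquad 4\leq-L_j(c_k')\leq6\quad\text{if }k\neq j .
\end{equation}
Let $\sigma_{jk}$ be a primitive of $|L_j(c_k')|^{1/2}$. For $x\in\R^2$ and $s>0$, let $W_k^j(x,s)$ be the operator on $L^2(\R)$ with kernel
$$
\exp\Big(-ix\cdot\big(c_k(\alpha)-c_k(\beta)\big)-s\big(\sigma_{jk}(\alpha)-\sigma_{jk}(\beta)\big)^2\Big).
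$$
It is a positive operator because the Gaussian is a positive definite function. By Schur's test it is bounded and depends smoothly on $(x,s)$ in the operator norm. With $\nabla=\nabla_x$, we put
$$
D_j=\sqrt s\,(e_j\cdot\nabla)W_j^j,\qquad \cC(x,s)=\tr(D_1F_{12}D_2F_{23}D_3F_{31}).
$$

Let $U_k$ denote multiplication by $e^{ix\cdot c_k}$. Then $W^j_k(x,s)=U_k^*W_k^j(0,s)U_k$, and the same relation holds for the derivatives of $W_k^j$. Moreover, $U_jF_{jk}U_k^*$ are the operators associated with the translates $f_l(\cdot+x)$. \emph{When proving a pointwise estimate, we may therefore assume that $x=0$.}

\medskip
We need a small amount of symbolic calculus. From now on $R=\sqrt s\geq1$. Set
$$
P=(1-R^{-2}\partial_\alpha^2)^{-2},\qquad V=R^{-1}P^2 .
$$
If $K=PK'P$ with $K'$ bounded, we write $\|K\|_R=R\|K'\|$. Then $\|V\|_R=1$, and $\pm K\leq\|K\|_RV$ if $K$ is self-adjoint. An \emph{amplitude} is a smooth function $q(\alpha,\beta,u)$ which, together with all its derivatives, decays rapidly in $u$, uniformly in $\alpha$ and $\beta$. We denote by $\Op(q)$ the operator with kernel $q(\alpha,\beta,R(\alpha-\beta))$. The last part of the next lemma is a standard form of the sharp G\aa rding inequality.

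\begin{lm}\label{L:calculus}
Let $q$ be an amplitude.

{\rm(a)} We have $\|\Op(q)\|_R\lesssim1$.

{\rm(b)} If $q(\alpha,\alpha,u)=0$ for all $\alpha$ and $u$, then $\|\Op(q)\|_R\lesssim R^{-1}$.

{\rm(c)} If $\Op(q)$ is self-adjoint and $q(\alpha,\alpha,\cdot)$ has a non-negative Fourier transform for each $\alpha$, then $\Op(q)\geq-CR^{-1/2}V$.
\end{lm}

\begin{proof}
Applying $P^{-1}$ in both variables to the kernel of $\Op(q)$, we get a function bounded by $C(1+R|\alpha-\beta|)^{-2}$. Thus (a) follows from Schur's test. In case (b) we have $q=(\alpha-\beta)q_1$ with an amplitude $q_1$, and so $\Op(q)=R^{-1}\Op(uq_1)$.

For (c), take a real $g\in C_c^\infty(\R)$ with $\|g\|_2=1$. The kernel
$$
R^{1/2}\int g\big(R^{1/2}(\alpha-a)\big)\,q\big(a,a,R(\alpha-\beta)\big)\,g\big(R^{1/2}(\beta-a)\big)\,da
$$
defines a positive operator. With $h=R^{-1/2}$, this operator equals $\Op(q_h)$, where
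$$
q_h(\alpha,u)=\int g(z)g(z-hu)\,q(\alpha-hz,\alpha-hz,u)\,dz .
$$
The amplitudes $(q_h-q_0)/h$ obey uniform bounds, and $q_0(\alpha,u)=q(\alpha,\alpha,u)$. By (a) and (b), $\|\Op(q)-\Op(q_h)\|_R\lesssim R^{-1/2}$.
\end{proof}

Let $W=W_k^j$ and $w=\exp(-(\sigma_{jk}^\flat)^2u^2)$. At $x=0$ we have, for $e\in\R^2$,
\begin{gather*}
W=\Op(w),\qquad R\,(e\cdot\nabla)W=\Op\big(-iu\,(e\cdot c_k^\flat)w\big),\\
s\,\partial_sW=-\Op\big(u^2(\sigma_{jk}^\flat)^2w\big),\qquad s\,L_j(\nabla)W=-\Op\big(u^2L_j(c_k^\flat)w\big).
\end{gather*}
Since $c_k^\flat=e_k+\phi_k^\flat e_k^\perp$, Lemma~\ref{L:calculus} yields
\begin{align}
\|W\|_R+R\|\nabla W\|_R&\lesssim1,\label{E:size}\\
\|(e_k^\perp\cdot\nabla)W-\theta_k\,(e_k\cdot\nabla)W\|_R&\lesssim R^{-2},\label{E:slope}\\
\|\partial_sW\mp L_j(\nabla)W\|_R&\lesssim R^{-3},\label{E:flow}
\end{align}
with the upper sign in~\eqref{E:flow} if $k=j$ and the lower sign otherwise.

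The size of the operators $F_{jk}$ is measured by the local averages
$$
a_j(x,s)=\Big(\frac1s\int_{\R^2}|f_j(y)|^2\Big(1+\frac{|x-y|}{\sqrt s}\Big)^{-8}dy\Big)^{1/2}.
$$
We note that $a_j(x,s)\lesssim\cM f_j(y)$ whenever $|x-y|\leq2\sqrt s$.

\begin{lm}\label{L:HS}
For $s\geq1$ we have $\|PF_{j,j+1}P\|_\HS\lesssim R\,a_j(0,s)$. Consequently,
\begin{equation}\label{E:single}
|\cC(x,s)|\lesssim a_1(x,s)\,a_2(x,s)\,a_3(x,s).
\end{equation}
\end{lm}

\begin{proof}
For $g$ on $\R^2$, let $\|g\|_*=\|(1-R^{-2}\Delta)^{-2}g\|_2$. By the Plancherel identity, $\|\wh{f_j}\|_*\lesssim R\,a_j(0,s)$, and the operator $K$ with kernel $g$ satisfies $\|PKP\|_\HS\leq\|g\|_*$. The dual of the norm $\|\cdot\|_*$ is equivalent to $\sum_{|\gamma|\leq4}R^{-|\gamma|}\|\partial^\gamma g\|_2$. Hence, uniformly in $R\geq1$,
$$
\|b\cdot(g\circ\kappa_{j,j+1})\|_*\lesssim\|b\|_{C^4}\|g\|_* .
$$
The $(l,l')$ entry of the kernel of $F_{j,j+1}$ has the form $b\cdot(\wh{f_j}\circ\kappa_{j,j+1})$ with $\|b\|_{C^4}\lesssim(1+l+l')^42^{-l-l'}$. Summing over the entries proves the first claim. To obtain~\eqref{E:single} at $x=0$, write $D_j=R^{-1}PD_j'P$ with $\|D_j'\|\lesssim1$.
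\end{proof}

We can now identify the multiplier represented by $\cC$.

\begin{lm}\label{L:symbol}
There are smooth real functions $t,b,r$ on $\R^4$ such that $b>0$, the function $t$ is a defining function of $\Sigma$ near the origin, and the symbol $m_0=b\sgn t+r$ is bounded and satisfies
$$
|\Lambda_{m_0}(f_1,f_2,f_3)|\lesssim\int_1^\infty\int_{\R^2}|\cC(x,s)|\,dx\,\frac{ds}s
$$
for all Schwartz functions $f_1,f_2$ and all $f_3\in L^2(\R^2)$.
\end{lm}

\begin{proof}
Assume first that $f_3$ is a Schwartz function too. We write the trace as an integral of kernels, denoting the variables of $D_j$ by $(\alpha_j,\beta_j)$. We then pass to the coordinates $\xi_j=c_j(\beta_j)-c_{j+1}(\alpha_{j+1})$ on $\R^6$. With $t_j=\alpha_j-\beta_j$ and $Q=\sum_j(\sigma_{jj}(\alpha_j)-\sigma_{jj}(\beta_j))^2$, this gives
$$
\cC(x,s)=i\int_{\R^6}\omega\,s^{3/2}t_1t_2t_3\,e^{-sQ}\,e^{ix\cdot(\xi_1+\xi_2+\xi_3)}\prod_{j=1}^3\wh{f_j}(\xi_j)\,d\xi_j .
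$$
Here $\omega$ is the absolute value of the Jacobian multiplied by three factors of the form $v_j^\top v_k=(1-\theta_j\theta_k/\eps^2)^{-1}$. It is smooth, has bounded derivatives and is comparable to $1$. By Fourier inversion,
\begin{equation}\label{E:ms}
\int_{\R^2}\cC(x,s)\,dx=4\pi^2i\,\Lambda_{m_s}(f_1,f_2,f_3),\qquad m_s=\omega\,s^{3/2}t_1t_2t_3\,e^{-sQ},
\end{equation}
where $m_s$ is restricted to the subspace $\xi_1+\xi_2+\xi_3=0$. By~\eqref{E:single} we have $\int|\cC|\,dx\lesssim\|f_1\|_\infty\|f_2\|_2\|f_3\|_2$ for $s\geq1$, so~\eqref{E:ms} extends to $f_3\in L^2$.

On that subspace, $\sum_jt_jc_j^\flat(\alpha_j,\beta_j)=0$. Since $|c_j^\flat-e_j|\leq\eps$, Cramer's rule shows that $t_j=b_jt$, where $t=t_1$ and the $b_j$ are smooth functions comparable to $1$. Thus $t=0$ if and only if $\alpha_j=\beta_j$ for all $j$, which near the origin describes $\Sigma$. The differential of $t$ at the origin is the function $t$ of the flat case $\phi_j=0$, a nonzero linear form. Finally, $Q=t^2\sum_j(b_j\sigma_{jj}^\flat)^2$, and therefore
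$$
\int_0^\infty m_s\,\frac{ds}s=b\sgn t,\qquad b=\frac{\sqrt\pi}2\,\omega\,b_1b_2b_3\Big(\sum_j(b_j\sigma_{jj}^\flat)^2\Big)^{-3/2}.
$$
The function $r=-\int_0^1m_s\,ds/s$ is smooth, and $\int_1^\infty|m_s|\,ds/s\leq b\lesssim1$. It remains to integrate~\eqref{E:ms} over $s\geq1$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

For a bounded open set $E\subset\R^2$, we write $d_E(x)=\dist(x,\R^2\setminus E)$. Both parts of Theorem~\ref{T:main} will be deduced from the following proposition.

\begin{prop}\label{P:tent}
Let $f_1,f_2,f_3\in L^2(\R^2)$, and let $E'\subset E$ be bounded open sets such that $\cM f_j\leq N_j$ outside $E'$ for $j=1,2,3$. Then
$$
\iint_{\{s\geq1,\ d_{E'}(x)\leq\sqrt s<d_E(x)\}}|\cC(x,s)|\,dx\,\frac{ds}s\lesssim N_1N_2N_3\,|E| .
$$
\end{prop}

The proof requires three lemmas. We call a point $(x,s)$ \emph{good} if $s\geq1$ and $a_j(x,s)\leq1$ for all $j$. If $(0,s)$ is good and $K\geq0$, then Lemma~\ref{L:HS} and the inequality $K\leq\|K\|_RV$ give
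\begin{equation}\label{E:PB}
\|PF_{jk}K^{1/2}\|_\HS^2\lesssim R\,\|K\|_R .
\end{equation}
We will combine this with the estimate
\begin{equation}\label{E:BKB}
\|B^*KB'\|_{\tr}\leq R^{-1}\|K\|_R\,\|PB\|_\HS\,\|PB'\|_\HS,
\end{equation}
which is immediate from the definition of $\|K\|_R$. In particular, if $B$ is a row consisting of one or both of the operators $F_{kl}(W_l^j)^{1/2}$, $l\neq k$, then
\begin{equation}\label{E:basic}
\|B^*KB\|_{\tr}\lesssim\|K\|_R .
\end{equation}
The parameter $\lambda$ will be subject to the condition
\begin{equation}\label{E:lambda}
\lambda\geq C_0s^{-1/8}=C_0R^{-1/4},
\end{equation}
where $C_0\geq1$ is the constant fixed in the next proof. The first lemma shows that the derivative of $W_k^j$ in the direction $e_k^\perp$ is small compared with the derivative in the direction $e_k$, in the norm~\eqref{E:bracket}.

\begin{lm}\label{L:transverse}
Let $(x,s)$ be good and let $\lambda$ satisfy~\eqref{E:lambda}. Let $W=W_k^j$, let $B$ be a row as in~\eqref{E:basic}, and let $\Gamma=B^*WB$. Then
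$$
\big[B^*((e_k^\perp\cdot\nabla)W)B\big]_\Gamma\leq\tfrac1{50}\big[B^*((e_k\cdot\nabla)W)B\big]_\Gamma+C\lambda^{-1}s^{-1}.
$$
\end{lm}

\begin{proof}
Take $x=0$. By~\eqref{E:shift}, $\theta_kB=\eps BS$, where $S$ acts on each component of the domain of $B$. Lemma~\ref{L:calculus}(c), applied to $\eps^2W-\theta_kW\theta_k$, and~\eqref{E:basic} give
$$
S^*\Gamma S=\eps^{-2}B^*\theta_kW\theta_kB\leq\Gamma+CR^{-1/2}.
$$
If $C_0$ is large enough, it follows that $S^*(\lambda+\Gamma)S\leq2(\lambda+\Gamma)$. Let $X=(e_k\cdot\nabla)W$. By Lemma~\ref{L:transfer},
$$
[B^*\theta_kXB]_\Gamma=\eps\,[S^*B^*XB]_\Gamma\leq\sqrt2\,\eps\,[B^*XB]_\Gamma .
$$
In view of~\eqref{E:slope}, \eqref{E:basic} and~\eqref{E:bracket}, replacing $\theta_kX$ by $(e_k^\perp\cdot\nabla)W$ changes the left-hand side by at most $C\lambda^{-1}R^{-2}$.
\end{proof}

The \emph{dissipation} at the vertex $j$ is defined by
$$
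\cD_{j,\lambda}(x,s)=[B^*D_jB]^2_{B^*W_j^jB,\lambda},\quad\text{where }B=\big(F_{jk}(W_k^j)^{1/2}\big)_{k\neq j}.
$$
The next lemma, which is the main step of the proof, bounds it by a divergence.

\begin{lm}\label{L:energy}
For each $j$ and $\lambda>0$ there are a smooth function $\cE$ and a smooth vector field $\cF$ on $\R^2\times(0,\infty)$ such that, at every good point satisfying~\eqref{E:lambda},
$$
|\cE|+\sqrt s\,|\cF|\lesssim\lambda^{-1}\quad\text{and}\quad\frac{\cD_{j,\lambda}}{2s}\leq\partial_s\cE-\dv_x\cF+C\lambda^{-1}s^{-3/2}.
$$
\end{lm}

\begin{proof}
By symmetry we may take $j=1$. We write
$$
W_k=W_k^1,\quad\partial=e_1\cdot\nabla,\quad\partial_\perp=e_1^\perp\cdot\nabla,\quad\square=L_1(\nabla)=\partial^2-7\partial_\perp^2,
$$
and $M_k=F_{1k}W_kF_{k1}$ for $k=2,3$. Let $M$ be one of the three positive trace class operators $M_2$, $M_3$, $M_2+M_3$. Let $B$ be the corresponding row, so that $M=BB^*$, and set
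$$
\Gamma=B^*W_1B,\qquad\Gamma'=W_1^{1/2}MW_1^{1/2}.
$$
The function $\ell(W,M)=\log\det(I+\lambda^{-1}WM)$ of a bounded operator and a trace class operator is smooth near every pair of positive operators. We indicate its derivatives in the first and second argument by subscripts. Since $\det(I+XY)=\det(I+YX)$, formula~\eqref{E:logdet} shows that at $(W_1,M)$, and for self-adjoint $X$ and $Y$,
\begin{align*}
\ell_1(X)&=\tr\big((\lambda+\Gamma)^{-1}B^*XB\big),&\ell_{11}(X,X)&=-\mathsf r_M(X)^2,\\
\ell_2(Y)&=\tr\big((\lambda+\Gamma')^{-1}W_1^{1/2}YW_1^{1/2}\big),&\ell_{22}(Y,Y)&=-\mathsf c_M(Y)^2,
\end{align*}
where $\mathsf r_M(X)=[B^*XB]_\Gamma$ and $\mathsf c_M(Y)=[W_1^{1/2}YW_1^{1/2}]_{\Gamma'}$. Define
\begin{align*}
\cE_M&=\ell(W_1,M),\\
\cF_M&=\big(\ell_1(\partial W_1)-\ell_2(\partial M)\big)e_1-7\big(\ell_1(\partial_\perp W_1)-\ell_2(\partial_\perp M)\big)e_1^\perp .
\end{align*}
We let $\cE$ and $\cF$ be the sums of $\cE_M$ and $\cF_M$ over the three choices of $M$.

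At a good point with $x=0$, estimate~\eqref{E:basic} gives
\begin{equation}\label{E:first}
0\leq\cE_M\lesssim\lambda^{-1},\qquad|\ell_1(K)|+|\ell_2(F_{1k}KF_{k1})|\lesssim\lambda^{-1}\|K\|_R .
\end{equation}
Together with~\eqref{E:size}, this proves the bounds for $\cE$ and $\cF$.

When we compute $\dv\cF_M$ by the chain rule, each of the mixed terms $\ell_{12}(\partial W_1,\partial M)$ and $\ell_{12}(\partial_\perp W_1,\partial_\perp M)$ appears twice, with opposite signs. Hence
\begin{align*}
\dv\cF_M={}&\ell_1(\square W_1)-\ell_2(\square M)-\mathsf r_M(\partial W_1)^2+7\mathsf r_M(\partial_\perp W_1)^2\\
&+\mathsf c_M(\partial M)^2-7\mathsf c_M(\partial_\perp M)^2 .
\end{align*}
On the other hand, \eqref{E:flow} and~\eqref{E:first} show that
$$
\partial_s\cE_M=\ell_1(\square W_1)-\ell_2(\square M)+O(\lambda^{-1}s^{-3/2}).
$$
Therefore,
\begin{equation}\label{E:identity}
\begin{split}
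\partial_s\cE_M-\dv\cF_M={}&\big(\mathsf r_M(\partial W_1)^2-7\mathsf r_M(\partial_\perp W_1)^2\big)\\
&+\big(7\mathsf c_M(\partial_\perp M)^2-\mathsf c_M(\partial M)^2\big)+O(\lambda^{-1}s^{-3/2}).
\end{split}
\end{equation}

Put $\delta=\lambda^{-1}s^{-1}$. By~\eqref{E:lambda}, $\delta^2\leq\lambda^{-1}s^{-3/2}$. Lemma~\ref{L:transverse} shows that the first parenthesis in~\eqref{E:identity} is at least $\frac12\mathsf r_M(\partial W_1)^2-C\delta^2$. For $M=M_2+M_3$ we have $\mathsf r_M(\partial W_1)^2=\cD_{1,\lambda}/s$. It thus remains to check that the second parentheses add up to at least $-C\delta^2$.

Fix $k\in\{2,3\}$ and set $\mathsf n(K)=\mathsf c_{M_k}(F_{1k}KF_{k1})$. With $B_k=F_{k1}W_1^{1/2}$ we have $\mathsf n(K)=[B_k^*KB_k]_{B_k^*W_kB_k}$. So Lemma~\ref{L:transverse} applies again and gives
$$
\mathsf n\big((e_k^\perp\cdot\nabla)W_k\big)\leq\tfrac1{50}\nu+C\delta,\qquad\text{where }\nu=\mathsf n\big((e_k\cdot\nabla)W_k\big).
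$$
Since $|e_1\cdot e_k|=1/2$ and $|e_1^\perp\cdot e_k|=\sqrt3/2$, we deduce that
$$
\mathsf c_{M_k}(\partial M_k)\leq\Big(\frac12+\frac1{50}\Big)\nu+C\delta,\qquad\mathsf c_{M_k}(\partial_\perp M_k)\geq\Big(\frac{\sqrt3}2-\frac1{50}\Big)\nu-C\delta .
$$
The quotient of the two coefficients is less than $2/3$, and hence
\begin{equation}\label{E:edge}
\mathsf c_{M_k}(\partial M_k)^2\leq\mathsf c_{M_k}(\partial_\perp M_k)^2+C\delta^2 .
\end{equation}
For $M=M_2+M_3$, the last assertion of Lemma~\ref{L:transfer} gives $\mathsf c_M\leq\mathsf c_{M_k}$, so that
$$
\mathsf c_M(\partial M)^2\leq2\sum_{k=2,3}\mathsf c_{M_k}(\partial M_k)^2 .
$$
The sum of the second parentheses is consequently at least
$$
\sum_{k=2,3}\big(7\mathsf c_{M_k}(\partial_\perp M_k)^2-3\mathsf c_{M_k}(\partial M_k)^2\big),
$$
and this is at least $-C\delta^2$ by~\eqref{E:edge}.
\end{proof}

The third lemma bounds $\cC$ by the dissipation.

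\begin{lm}\label{L:pointwise}
There is a constant $C_1$ such that, at every good point,
$$
|\cC(x,s)|\lesssim s^{-1/16}+\sum_{j=1}^3\ \sum_{\substack{\tau\in2^\Z,\ \tau\leq C_1\\ \tau^2\geq C_0s^{-1/8}}}\tau^3\,\cD_{j,\tau^2}(x,s).
$$
\end{lm}

\begin{proof}
Take $x=0$ and consider the positive injective operator
$$
\wt W=\Op(e^{-3u^2})+R^{-1/2}V,
$$
which satisfies $\|\wt W\|_R\lesssim1$. The Fourier transform of $e^{-\gamma u^2}$ is $\sqrt{\pi/\gamma}\,e^{-y^2/4\gamma}$. If $\frac12\leq\gamma\leq1$, this function and its derivative are bounded by $Ce^{-y^2/12}$. If $4\leq\gamma\leq6$, it is at least $C^{-1}e^{-y^2/12}$. Thus~\eqref{E:widths} and Lemma~\ref{L:calculus}(c) yield
\begin{equation}\label{E:order}
\pm D_j\leq C\wt W,\qquad W_j^j\leq C\wt W,\qquad\wt W\leq C(W_k^j+R^{-1/2}V)\quad\text{if }k\neq j .
\end{equation}
By the first inequality, $D_j=\wt W^{1/2}d_j\wt W^{1/2}$ with $\|d_j\|\leq C$. We regard $d_j$ as an operator on $\cH^3$ acting in the $j$-th summand and vanishing on the others. Let $A$ be the self-adjoint operator on $\cH^3$ with zero diagonal blocks and with $A_{jk}=\wt W^{1/2}F_{jk}\wt W^{1/2}$ for $j\neq k$. Then $\|A\|_\HS\lesssim1$ by~\eqref{E:PB} and~\eqref{E:BKB}, and
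$$
\cC(0,s)=\tr(d_1Ad_2Ad_3A).
$$

We claim that, under condition~\eqref{E:lambda},
\begin{equation}\label{E:claim}
[Ad_jA]^2_{A^2,\lambda}\lesssim\cD_{j,\lambda}+\lambda^{-2}R^{-1/2}.
\end{equation}
Let $j=1$, let $B$ be the row in the definition of $\cD_{1,\lambda}$, and let $\Gamma=B^*W_1^1B$. The row $\wt B=(0,F_{12}\wt W^{1/2},F_{13}\wt W^{1/2})$ satisfies
$$
Ad_1A=\wt B^*D_1\wt B,\qquad\wt B^*\wt W\wt B\leq A^2 .
$$
The last inequality in~\eqref{E:order} and the factorization lemma of Douglas~\cite{Do} give bounded operators $Z_k,Z_k'$, of norm at most $C$, such that
$$
\wt W^{1/2}=(W_k^1)^{1/2}Z_k+R^{-1/4}V^{1/2}Z_k',\qquad k=2,3 .
$$
It follows that $\wt B=BZ+B'$, where $Z\colon\cH^3\to\cH^2$ has norm at most $C$ and, by~\eqref{E:PB}, $\|PB'\|_\HS\lesssim R^{1/4}$. Now~\eqref{E:BKB} implies
\begin{equation}\label{E:compare}
\|\wt B^*K\wt B-Z^*B^*KBZ\|_{\tr}\lesssim R^{-1/4}\|K\|_R .
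\end{equation}
Taking $K=W_1^1$ and using~\eqref{E:order}, we get $Z^*\Gamma Z\leq CA^2+CR^{-1/4}$. Hence $Z^*(\lambda+\Gamma)Z\leq C(\lambda+A^2)$, and Lemma~\ref{L:transfer} gives
$$
[Z^*B^*D_1BZ]^2_{A^2}\lesssim[B^*D_1B]^2_\Gamma=\cD_{1,\lambda}.
$$
Estimate~\eqref{E:compare} with $K=D_1$, together with~\eqref{E:bracket}, now proves~\eqref{E:claim}.

We finish by applying Lemma~\ref{L:trace} to constant multiples of the $d_j$, with $\tau_0=C_0^{1/2}R^{-1/8}$. The second term in~\eqref{E:claim} contributes at most a constant times $\sum_{\tau\geq\tau_0}\tau^{-1}R^{-1/2}\lesssim R^{-3/8}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tent}]
By homogeneity we may assume that $N_1=N_2=N_3$ is a small constant, chosen so that all points with $s\geq1$ and $d_{E'}(x)\leq2\sqrt s$ are good. Let $\varrho\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $s\geq1$ set
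$$
\zeta(x,s)=\varrho\big(d_{E'}(x)/\sqrt s\big)\,\Big(1-\varrho\big(2d_E(x)/\sqrt s\big)\Big).
$$
This is a compactly supported Lipschitz function which equals $1$ on the region of integration. Its support consists of good points with $x\in E$. The function $s|\partial_s\zeta|+\sqrt s|\nabla\zeta|$ is bounded, and it vanishes unless $\sqrt s$ is comparable to $d_{E'}(x)$ or to $d_E(x)$. Thus
\begin{equation}\label{E:zeta}
\int_1^\infty\int_{\R^2}\big(|\partial_s\zeta|+s^{-1/2}|\nabla\zeta|\big)\,dx\,ds\lesssim|E| .
\end{equation}
Fix $\lambda>0$ and let $s_\lambda=\max\{1,(C_0/\lambda)^8\}$. We multiply the differential inequality of Lemma~\ref{L:energy} by $\zeta$ and integrate by parts over $s\geq s_\lambda$. The boundary term at $s=s_\lambda$ is $O(\lambda^{-1}|E|)$, and so~\eqref{E:zeta} gives
$$
\int_{s_\lambda}^\infty\int_{\R^2}\zeta\,\cD_{j,\lambda}\,dx\,\frac{ds}s\lesssim\lambda^{-1}|E| .
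$$
Combining this with Lemma~\ref{L:pointwise}, we conclude that
$$
\int_1^\infty\int_{\R^2}\zeta\,|\cC|\,dx\,\frac{ds}s\lesssim|E|+\sum_{\tau\in2^\Z,\ \tau\leq C_1}\tau^3\tau^{-2}|E|\lesssim|E| .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We first prove both estimates for the symbol $m_0$ of Lemma~\ref{L:symbol}. Assume~\eqref{E:local}, and let $f_j$ be Schwartz functions with $\|f_j\|_{p_j}=1$. The sets
$$
E_k=\bigcup_{j=1}^3\{\cM f_j>2^{k/p_j}\},\qquad k\in\Z,
$$
are bounded and open. They decrease with $k$, are empty for large $k$, and exhaust $\R^2$ as $k\to-\infty$. The regions $\{d_{E_k}(x)\leq\sqrt s<d_{E_{k-1}}(x)\}$ therefore cover all points $(x,s)$. By Lemma~\ref{L:symbol} and Proposition~\ref{P:tent},
$$
|\Lambda_{m_0}(f_1,f_2,f_3)|\lesssim\sum_{k\in\Z}2^k|E_{k-1}|\lesssim\sum_{j=1}^3\|\cM f_j\|_{p_j}^{p_j}\lesssim1,
$$
where we used that $p_j>2$.

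We turn to the weak type estimate. Let $Y$ be a bounded set of positive measure, and let $f_1,f_2$ be Schwartz functions with $\|f_1\|_2^2=\|f_2\|_2^2=|Y|$. It suffices to find $Y'\subset Y$ with $|Y'|\geq|Y|/2$ such that $|\Lambda_{m_0}(f_1,f_2,f_3)|\lesssim|Y|$ whenever $|f_3|\leq\one_{Y'}$. Choose a constant $N\geq1$ so large that $E_0=\{\cM f_1>N\}\cup\{\cM f_2>N\}$ has measure at most $|Y|/2$, and let $Y'=Y\setminus E_0$. For $k<0$, put $E_k=\bigcup_{j=1}^3\{\cM f_j>2^kN\}$. Then $|E_k|\lesssim4^{-k}|Y|$. Since $\cM f_3\leq1$, Proposition~\ref{P:tent} shows that the region $\sqrt s\geq d_{E_0}(x)$ contributes at most a constant times
$$
\sum_{k\leq0}8^k|E_{k-1}|\lesssim|Y| .
$$
If $R=\sqrt s<d=d_{E_0}(x)$, then $a_j(x,s)\leq(d/R)\,a_j(x,d^2)\lesssim d/R$ for $j=1,2$. Also $a_3(x,s)\lesssim(R/d)^3$, because $f_3$ vanishes within distance $d$ of $x$. By~\eqref{E:single}, $|\cC(x,s)|\lesssim R/d$, and so this region contributes at most $C|E_0|$.

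Next, we observe that all the estimates in question are preserved when the symbol is multiplied by a function $g\in C_c^\infty(\R^4)$. Indeed, expanding in a Fourier series we can write
$$
g(\xi,\eta)=g_1(\xi)g_2(\eta)\sum_k\gamma_ke^{i(y_k\cdot\xi+y_k'\cdot\eta)}
$$
with $g_1,g_2\in C_c^\infty(\R^2)$ and $\sum|\gamma_k|^{1/2}<\infty$. Each term acts by convolving the two functions with Schwartz functions and translating them. The series is summed by the triangle inequality in $L^p$, and in $L^{1,\infty}$ by the elementary bound $\|\sum\gamma_kh_k\|_{1,\infty}\leq(\sum|\gamma_k|^{1/2})^2\sup\|h_k\|_{1,\infty}$. In particular, the estimates hold for every symbol in $C_c^\infty(\R^4)$.

By a partition of unity, we may now assume that $\chi$ is supported near a point of $\Sigma$, normalized as in Section~\ref{S:matrix}. Then, almost everywhere,
$$
m=\frac\chi2(1\pm\sgn t)=\frac\chi2\mp\frac{\chi r}{2b}\pm\frac\chi{2b}\,m_0,
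$$
and the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{T:convex}}\label{S:convex}

The set of triangles which fit into a unit disc,
$$
\Omega_0=\{(y_1-y_2,\,y_2-y_3):\ y_j\in\R^2,\ |y_j|<1\},
$$
is the image of a product of three discs under a surjective linear map. It is therefore bounded, open and convex. Let $c(\alpha)=(\cos\alpha,\sin\alpha)$ and
$$
z(\alpha_1,\alpha_2,\alpha_3)=\big(c(\alpha_1)-c(\alpha_2),\,c(\alpha_2)-c(\alpha_3)\big).
$$
Near $\alpha^0=(0,2\pi/3,4\pi/3)$, the map $z$ parametrizes a triangular hypersurface $\Sigma$.

If $\alpha$ is close to $\alpha^0$, there are numbers $\mu_j>0$ with $\sum\mu_j=1$ and $\sum\mu_jc(\alpha_j)=0$. The expression $\sum\mu_jc(\alpha_j)\cdot y_j$ depends only on the differences of the $y_j$, so it defines a linear form $l$ on $\R^4$. We have $l<1$ on $\Omega_0$ and $l(z(\alpha))=1$. Since $z(\alpha)$ lies in the closure of $\Omega_0$, this shows that $\Sigma\subset\partial\Omega_0$. Moreover, the function
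$$
\beta\mapsto1-l(z(\beta))=\sum_{j=1}^3\mu_j\big(1-\cos(\beta_j-\alpha_j)\big)
$$
has a non-degenerate minimum at $\alpha$. Hence $\{l=1\}$ is the tangent hyperplane of $\Sigma$, and the second fundamental form of $\Sigma$ is definite. Near $z_0=z(\alpha^0)$, both $\Sigma$ and $\partial\Omega_0$ are graphs over the tangent hyperplane, so they coincide there.

Let $Q_1,Q_2$ be small open squares centered at the two components of $z_0$, and let
$$
\Omega=\Omega_0\cap(Q_1\times Q_2).
$$
We can write $\one_\Omega=\one_{Q_1}(\xi)\one_{Q_2}(\eta)\,\chi\one_{\Omega_0}$, where $\chi$ is smooth and supported near $z_0$. Squares are linear multipliers on $L^q$ for $1<q<\infty$, so the positive assertion follows from Theorem~\ref{T:main}.

The negative assertion follows from Gautam's theorem~\cite[Corollary~1.1]{G}. It states that if a domain in $\R^4$ has smooth boundary and is strictly convex in some neighborhood of a boundary point, then its characteristic function is not a bilinear multiplier when $1<p_1,p_2,p_3<\infty$ and exactly one of these exponents is less than $2$. \qed

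\section{Proof of Theorem~\ref{T:perturbation}}\label{S:perturbation}

The idea is that a triangular hypersurface contains arbitrarily large grids, and that a small perturbation can move it independently at each point of a grid.

We normalize the curves as in Section~\ref{S:matrix}. A triple of vectors with zero sum can be written uniquely as $\xi_j=\beta_je_j-\alpha_{j+1}e_{j+1}$, and the three differences $\alpha_j-\beta_j$ then coincide. Their common value $\rho$ is a linear form in $z=(\xi_1,\xi_2)$, whose kernel is the tangent space of $\Sigma$ at the origin. Multiplying $\Phi$ by a positive constant, and replacing each $e_j$ by $-e_j$ if necessary, we arrange that $d\Phi(0)=\rho$.

Fix a Schwartz function $\varphi$ such that $\wh\varphi\geq0$ is compactly supported and $\wh\varphi(0)>0$. For $l,l'\in\Z$, let $\varphi_j^{l,l'}=\varphi(\cdot-y)$, where $y$ is determined by $y\cdot e_j=l$ and $y\cdot e_{j+1}=l'$. For $k\in\Z^3$, put $\nu(k)=k_1+k_2+k_3$. Then
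$$
\prod_{j=1}^3\big(\varphi_j^{k_j,k_{j+1}}\big)^\wedge(\xi_j)=e^{i\nu(k)\rho}\prod_{j=1}^3\wh\varphi(\xi_j).
$$
Let $h\in C_c^\infty(\R)$ be the density of the image of $\prod_j\wh\varphi(\xi_j)\,dz$ under $\rho$. We have $h(0)>0$, and $h$ is supported in some interval $(-N,N)$. Set $N_k=0$ if $\nu(k)>0$, and $N_k=N$ otherwise. Integration by parts shows that the numbers
$$
I_k=\int_{\R^4}\one_{\{\rho+N_k>0\}}e^{i\nu(k)\rho}\prod_{j=1}^3\wh\varphi(\xi_j)\,dz=\int_{-N_k}^\infty h(\rho)e^{i\nu(k)\rho}\,d\rho
$$
equal $ih(0)/\nu(k)+O(\nu(k)^{-2})$ if $\nu(k)>0$, and are $O((1+|\nu(k)|)^{-2})$ otherwise. Thus, for large $K$,
\begin{equation}\label{E:log}
\Big|\sum_{|k|_\infty\leq K}I_k\Big|\gtrsim K^2\log K .
\end{equation}

We construct $\psi=\sum_{K\geq1}\psi_K$ inductively. At stage $K$, choose distinct small positive numbers $\gamma_l$, $|l|\leq K$, and consider the distinct nonzero points
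$$
z^k=\big(c_1(\gamma_{k_1})-c_2(\gamma_{k_2}),\,c_2(\gamma_{k_2})-c_3(\gamma_{k_3})\big)\in\Sigma,\qquad|k|_\infty\leq K .
$$
Let $\chi_k$ be smooth functions equal to $1$ near $z^k$. We take their supports to be pairwise disjoint, disjoint from the supports used at the earlier stages, and contained in $U\cap\{0<|z|<1/K\}$. Put $\psi_K=\delta\sum_kN_k\chi_k$, where $\delta=\delta_K>0$. As $\delta\to0$,
$$
\delta^{-1}(\Phi+\psi_K)(z^k+\delta z)\longrightarrow d\Phi(z^k)z+N_k
$$
locally uniformly in $z$. Also, $d\Phi(z^k)\to\rho$ as the $\gamma_l$ tend to zero. Choosing first the $\gamma_l$ and then $\delta$ small enough, we achieve that $\|\psi_K\|_{C^K}$ is as small as we wish and that
$$
I_k'=\int_{\R^4}\one_{\{\Phi+\psi>0\}}(z^k+\delta z)\,e^{i\nu(k)\rho}\prod_{j=1}^3\wh\varphi(\xi_j)\,dz
$$
satisfies $|I_k'-I_k|\leq1/K$. Here we use that, for small $\delta$, the relevant points $z^k+\delta z$ lie in the set where $\chi_k=1$, on which $\psi=\psi_K$. The series defining $\psi$ converges in $C^\infty$, and its sum vanishes to infinite order at the origin.

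Suppose that $T_m$ is bounded for some exponents $1\leq p_1,p_2,p_3\leq\infty$. Multiplying $m$ by a smooth function, as in the proof of Theorem~\ref{T:main}, we may assume that $\chi=1$ near the origin. Take independent random signs $\epsilon_l^j$ and, with the data of stage $K$, define
$$
g_j(x)=\sum_{|l|,|l'|\leq K}\epsilon_l^j\epsilon_{l'}^{j+1}\,e^{ix\cdot(c_j(\gamma_l)-c_{j+1}(\gamma_{l'}))/\delta}\,\varphi_j^{l,l'}(x).
$$
The centers of the functions $\varphi_j^{l,l'}$ lie on a lattice, so $\|g_j\|_{p_j}\lesssim K^{2/p_j}$. The symbol $m(\delta\,\cdot)$ has the same multiplier norm as $m$. Therefore,
$$
|\Lambda_{m(\delta\cdot)}(g_1,g_2,g_3)|\lesssim K^2 .
$$
After taking the expectation, only the terms with indices $(k_1,k_2)$, $(k_2,k_3)$, $(k_3,k_1)$ remain. For such a term the three modulation frequencies have zero sum, and the term equals $I_k'$ when $K$ is large. Hence $|\sum_kI_k'|\lesssim K^2$, which contradicts~\eqref{E:log}. \qed

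\begin{rmk}\label{R:strong}
In the setting of Theorem~\ref{T:main}, $T_m$ is unbounded from $L^2\times L^2$ to $L^1$ unless $\chi$ vanishes on $\Sigma$. Indeed, dilating about a point of $\Sigma$ where $\chi\neq0$ would give the same bound for the symbol $\one_{\{\rho>0\}}$. Test it on
$$
g_1=\sum_l\epsilon_l^1\varphi_1^{l,0},\quad g_2=\sum_{l'}\epsilon_{l'}^3\varphi_2^{0,l'},\quad g_3=\sum_{l,l'}\epsilon_l^1\epsilon_{l'}^3\sgn(l+l')\varphi_3^{l',l},
$$
where $|l|,|l'|\leq K$. By the computation above, the expectation of the trilinear form has size $K\log K$, whereas $\|g_1\|_2\|g_2\|_2\|g_3\|_\infty\lesssim K$.
\end{rmk}

\section{Comparison of Theorem~\ref{T:main} with other multiplier theorems}\label{S:comparison}

The criteria of~\cite{GHS,KMT,S} give the strong $L^2\times L^2\to L^1$ estimate and depend only on the size of the symbol and of its derivatives. Theorem~\ref{T:main} is of a different nature. Its symbols fail the strong estimate by Remark~\ref{R:strong}, and by Theorem~\ref{T:perturbation} their boundedness in the local $L^2$ range is not stable under small diffeomorphisms of $\R^4$.

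If the three curves are lines, then Theorem~\ref{T:main} and a dilation argument show that~\eqref{E:tht} is bounded in the range~\eqref{E:local}. We thus recover the $L^3\times L^3\to L^{3/2}$ bound of~\cite{OA}, though not the maximal estimate proved there. For further examples, write $\xi=(\xi',\xi'')$ and $\eta=(\eta',\eta'')$. The curves $(-\alpha^2,\alpha)$, $(\alpha,0)$, $(\alpha^2,-\alpha)$ show that the theorem applies to the hypersurface
$$
\xi'+\eta'+(\xi'')^2+(\eta'')^2=0,\qquad\xi''\neq\eta'' .
$$
The curves $(0,\alpha)$, $(-\cos\alpha,\sin\alpha)$, $(\alpha,0)$ show that it applies to the twisted circle $(\xi')^2+(\eta'')^2=1$, $\xi'\eta''\neq0$.

Our hypothesis can also be stated without a parametrization. Suppose that $\nabla_\xi\Phi$ and $\nabla_\eta\Phi$ are linearly independent on $\Sigma=\{\Phi=0\}$. The level curves of $\eta$, $\xi+\eta$ and $\xi$ define three line fields which span the tangent spaces of $\Sigma$. Then $\Sigma$ is triangular if and only if any two of these line fields span an integrable distribution. Necessity is clear from~\eqref{E:triangular}. Conversely, first integrals of the three distributions give local coordinates $\alpha_1,\alpha_2,\alpha_3$ with $\partial_1\eta=\partial_2(\xi+\eta)=\partial_3\xi=0$. It follows that $\partial_1\partial_2\xi=0$, and integration yields~\eqref{E:triangular}. This condition resembles the zero-curvature condition by which Parcet, de la Salle and Tablate~\cite{PST} characterized idempotent Schur multipliers. It places no restriction on the sign or the rank of the second fundamental form.

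The sphere in $\R^4$ is not triangular: its sections $\{\eta=\text{const}\}$ are circles of varying radii, while those of~\eqref{E:triangular} are translates of a single curve. We do not know whether Theorem~\ref{T:main} holds for all real-analytic hypersurfaces on which $\nabla_\xi\Phi$ and $\nabla_\eta\Phi$ are independent. The perturbations in Theorem~\ref{T:perturbation} are not analytic, so they do not exclude this. We also leave open the strong type estimates on the open sides of the triangle~\eqref{E:local}.

\begin{thebibliography}{99}

\bibitem{BT} \'A. B\'enyi and R. H. Torres, \emph{Almost orthogonality and a class of bounded bilinear pseudodifferential operators}, Math. Res. Lett. \textbf{11} (2004), 1--11.

\bibitem{CHL} J. Chen, M. Hsu and F. Y.-H. Lin, \emph{A sharp H\"ormander condition for bilinear Fourier multipliers with Lipschitz singularities}, arXiv:2403.04721.

\bibitem{DT} C. Demeter and C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010), 201--256.

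\bibitem{DG} G. Diestel and L. Grafakos, \emph{Unboundedness of the ball bilinear multiplier operator}, Nagoya Math. J. \textbf{185} (2007), 151--159.

\bibitem{Do} R. G. Douglas, \emph{On majorization, factorization, and range inclusion of operators on Hilbert space}, Proc. Amer. Math. Soc. \textbf{17} (1966), 413--415.

\bibitem{D} P. Durcik, \emph{An $L^4$ estimate for a singular entangled quadrilinear form}, Math. Res. Lett. \textbf{22} (2015), 1317--1332.

\bibitem{F} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. (2) \textbf{94} (1971), 330--336.

\bibitem{G} S. Z. Gautam, \emph{On curvature and the bilinear multiplier problem}, Rev. Mat. Iberoam. \textbf{28} (2012), 351--369; arXiv:0907.4216.

\bibitem{GHS} L. Grafakos, D. He and L. Slav\'ikov\'a, \emph{$L^2\times L^2\to L^1$ boundedness criteria}, Math. Ann. \textbf{376} (2020), 431--455.

\bibitem{GL} L. Grafakos and X. Li, \emph{The disc as a bilinear multiplier}, Amer. J. Math. \textbf{128} (2006), 91--119.

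\bibitem{GR} L. Grafakos and M. C. Reguera, \emph{The bilinear multiplier problem for strictly convex compact sets}, in: Recent Developments in Real and Harmonic Analysis, Birkh\"auser, Boston, 2010.

\bibitem{KMT} T. Kato, A. Miyachi and N. Tomita, \emph{Boundedness of bilinear pseudo-differential operators of $S_{0,0}$-type on $L^2\times L^2$}, J. Pseudo-Differ. Oper. Appl. \textbf{12} (2021).

\bibitem{K} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. \textbf{28} (2012), 1143--1164.

\bibitem{LT} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. (2) \textbf{146} (1997), 693--724.

\bibitem{M} C. Muscalu, \emph{$L^p$ estimates for multilinear operators given by singular symbols}, Ph.D. thesis, Brown University, 2000.

\bibitem{OA} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint, September 2026, \texttt{github.com/openai/math}.

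\bibitem{PST} J. Parcet, M. de la Salle and E. Tablate, \emph{The local geometry of idempotent Schur multipliers}, Forum Math. Pi \textbf{13} (2025).

\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., Providence, 2005.

\bibitem{S} L. Slav\'ikov\'a, \emph{Bilinear Fourier multipliers and the rate of decay of their derivatives}, J. Approx. Theory \textbf{261} (2021), 105485.

\end{thebibliography}

\end{document}
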